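\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\newtheorem*{examples}{Examples}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\I{\mathbb{I}}
\def\CT{\mathcal{T}}
\def\CL{\mathcal{L}}
\def\CE{\mathcal{E}}
\def\CB{\mathcal{B}}
\def\al{\alpha}
\def\veps{\varepsilon}
\def\vphi{\varphi}
\def\vth{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Condensation, Universal Tails and Explosion in the\\ Inelastic Boltzmann Equation with Soft Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\{\mu_t:t\geq0\}$ solve the spatially homogeneous inelastic Boltzmann equation in $\R^d$, $d\geq2$, with angular cutoff and collision rate $|v-w|^\gamma$, $-2<\gamma<0$. The restitution coefficient is arbitrary and nothing is assumed on the initial probability measure. We show that one explicit exponent $\al$ governs the evolution. If $\al<0$, every solution forms an atom in finite time. If $\al\geq0$, no solution other than a point mass has an atom at a positive time. If $\al>0$, every such solution can be rescaled so that it is tight as $t\to+\infty$, and all its limit points have the exact tail $r^{-\al}$. They have infinite energy even when the initial datum is compactly supported, so the Ernst--Brito scenario fails for every datum. For regularly varying data we find the exact rate of explosion, or of cooling, including the constant.
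\end{abstract}

\section{Introduction}\label{sec:intro}
We study the long-time behaviour of a spatially homogeneous \textit{granular gas with soft potentials} in $\R^d$, $d\geq2$. Two particles with velocities $v,w$ and relative velocity $u=v-w$ collide at rate $|u|^{\gamma}$, where
\[
a:=-\gamma\in(0,2),
\]
and leave the collision with velocities
\[
v'=v-\tfrac{\beta}{2}(u-|u|\sigma),\qquad w'=w+\tfrac{\beta}{2}(u-|u|\sigma).
\]
Here $\beta\in[1/2,1)$, and $2\beta-1$ is the \textit{restitution coefficient}. The random unit vector $\sigma$ has probability density $b(\sigma\cdot u/|u|)$, with $b$ bounded above and below by positive constants. The equation reads
\begin{equation}\label{eq}
\frac{d}{dt}\int\vphi\,d\mu_t=\frac12\iint\CT\vphi(v,w)\,\mu_t(dv)\mu_t(dw),
\end{equation}
\[
\CT\vphi(v,w):=|u|^{-a}\,\E\big[\vphi(v')+\vphi(w')-\vphi(v)-\vphi(w)\big],\qquad \CT\vphi(v,v):=0.
\]
A \textit{solution} is a weakly continuous family of finite measures that satisfies \eqref{eq} for every $\vphi$ in $C^2_b(\R^d)$. Unless otherwise stated, it is defined for $t\geq0$ and consists of probability measures (p.m.'s).

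Two kinds of behaviour are known when the collision rate is constant. For data of finite energy, the rescaled solution approaches a self-similar profile of finite energy. This was conjectured by Ernst and Brito \cite{EB} and proved in \cite{BC,BCT}. For data of infinite energy there is a critical power tail, which is the tail of nontrivial equilibria \cite{PT,BLR,BLM}. For the inelastic Kac model, Bonomi, Perversi and Regazzini \cite{BPR} proved that, under a monotonicity condition, heavier tails cause \textit{explosion}: all the mass leaves every bounded set. They also bounded the rate of explosion from below; see \cite{CGR} for the elastic case. These works rely on the Fourier transform or on McKean trees, and hence on the constancy of the rate.

Less is known when the rate depends on the velocities. The Ernst--Brito conjecture has been proved for weakly inelastic hard spheres \cite{MM}, and the profile is known to be unique in dimension one for small $\gamma>0$ \cite{ABCLT}. For soft potentials, Qi \cite{Qi} constructed measure solutions and proved the propagation of moments. The formal analysis of \cite{ETB} places the limit of stability of freely cooling scaling states at $\gamma=0$. We know of no theorem describing what happens below that value. Dimensional analysis suggests that the whole gas stops in finite time, as it does in models whose dissipation is enhanced at low temperature \cite{MMR,Rey}. We shall see that this never happens for \eqref{eq}.

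The actual behaviour depends on a single number. Put $X:=(1-\sigma\cdot u/|u|)/2$ and
\[
A:=\frac{|v'-w|}{|u|}=\sqrt{1-\beta(2-\beta)X},\qquad B:=\frac{|w'-w|}{|u|}=\beta\sqrt X,\qquad S(q):=\E[A^q+B^q]-1 .
\]
The function $S$ is strictly decreasing and $S(1)>0>S(2)$. Let $p\in(1,2)$ be its zero, and set
\begin{equation}\label{alpha}
\al:=p+\gamma=p-a.
\end{equation}
This exponent was found formally by Ben-Naim and Machta \cite{BM,BMM} for the tails of stationary energy cascades. We prove that its sign decides whether a \textit{condensate}, that is an atom, forms. When $\al>0$, we prove that the tail $r^{-\al}$ emerges from \textit{every} datum other than a point mass, and we answer the question of \cite{BPR} on the rate of explosion, for \eqref{eq} and regularly varying data, by an asymptotic equality.

The paper is organized as follows. Section \ref{sec:prel} describes the probabilistic object that takes the place of the McKean trees. The results are stated in Section \ref{sec:main}, and the two theorems are proved in Section \ref{sec:proof}. Appendices A--D contain the proofs of three propositions and of a lemma. Appendix E treats the borderline case $\al=0$, and Appendix F the equilibria.

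\section{Preliminaries}\label{sec:prel}
The letters $c,C$ denote positive constants that may change from line to line. A function of $r\geq0$ is identified with the corresponding radial function on $\R^d$.

The points $w,w',v,v'$ are the vertices of a parallelogram with sides $A|u|$ and $B|u|$, and $1-\beta\leq A\leq1$, $B\leq1$. Hence
\begin{equation}\label{basic}
|\CT\vphi(v,w)|\leq\min\Big\{|u|^{2-a}\sup_{|x-v|\leq|u|}|\nabla^2\vphi(x)|,\ 4|u|^{-a}\|\vphi\|_\infty\Big\}.
\end{equation}
If $\mu_t$ is a solution, so is $M\mu_{Mt}$ for $M>0$, and so is the image of $\mu_{T+L^at}$ under $v\mapsto(v-x)/L$.

\begin{proposition}\label{compact}
Every p.m. is the initial datum of a solution. Any sequence of solutions with bounded masses, defined on intervals that exhaust an interval containing $0$, has a subsequence that converges vaguely at every time to a solution. If the sequence is tight at time $0$, the convergence is weak at every time.
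\end{proposition}

The proof is in Appendix A. Uniqueness is neither claimed nor needed: our results hold for all solutions.

Consider a particle of speed $r$ in a gas of unit mass at rest. At rate $r^{-a}$ it is replaced by two particles of speeds $Ar$ and $Br$, which then evolve in the same way. The mean of this \textit{cascade} has generator
\[
\CL\phi(r):=r^{-a}\,\E[\phi(Ar)+\phi(Br)-\phi(r)],
\]
and $\CL r^p=0$. It is a self-similar fragmentation of negative index, and such a process reaches the origin in finite time \cite{Fil,Ber}. As is customary, we follow one line of descent, chosen with weights $r^p$. Let $\xi,\xi_1,\xi_2,\dots$ have the law determined by $\E f(\xi)=\E[A^pf(A)+B^pf(B)]$, and let $E_0,E_1,\dots$ be standard exponential variables, all independent. The chosen line reaches the origin at time $r^aI$, where
\[
I:=\sum_{j\geq0}(\xi_1\cdots\xi_j)^aE_j .
\]
Let $k$ be the density of $I$. Then $r^\al k(\tau r^{-a})$ is the rate at which the conserved quantity $r^p$ arrives at the origin at time $\tau$. We put
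\[
\Phi(r):=r^\al k(r^{-a}/a),\qquad\Phi(0):=0,\qquad D:=a+d-1 .
\]

\begin{proposition}\label{flux}
\begin{itemize}
\item[\rm(i)] The density $k$ is positive and continuous on $(0,+\infty)$. It decays faster than any power at infinity, and $k(s)\asymp s^{(p+d-1)/a}$ as $s\to0$. In particular $\Phi(r)\asymp r^{-D}$ as $r\to+\infty$.
\item[\rm(ii)] The function $\Phi$ is smooth, $|(r\partial_r)^j\Phi|\leq C_{j,N}\min(r^N,r^{-D})$ for all $j,N\geq0$, and
\begin{equation}\label{eigen}
r\Phi'+\CL\Phi=\al\Phi .
\end{equation}
\item[\rm(iii)] $\E I^{-1+i\lambda}\neq0$ for every real $\lambda$, and $\E I^{-1}=a|S'(p)|$.
\end{itemize}
\end{proposition}

The proof is in Appendix B.

\section{Results}\label{sec:main}
We first exclude complete cooling in finite time.

\begin{proposition}\label{support}
If $\mu_T$ has bounded support for some $T>0$, then $\mu_t$ is one and the same point mass for all $t\in[0,T]$.
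\end{proposition}

This is proved in Appendix C. A part of the gas can nevertheless collapse onto a single velocity, and the first theorem says exactly when. Put
\[
\veps_T:=\int\min\big(1,|v|^2T^{-2/a}\big)\,\mu_0(dv).
\]
For every p.m. $\mu_0$ one has $\veps_T\to0$ as $T\to+\infty$.

\begin{theorem}\label{thm1}
\begin{itemize}
\item[\rm(i)] Let $\al<0$. There are $C,\kappa>0$, depending only on $d,a,\beta,b$, such that every solution satisfies
\[
\max_x\mu_T(\{x\})\geq1-C\veps_T^\kappa\qquad(T>0).
\]
\item[\rm(ii)] Let $\al\geq0$. If $\mu_0$ is not a point mass, then $\mu_T$ has no atoms, for every $T>0$.
\end{itemize}
\end{theorem}

The second theorem describes the solution when $\al>0$. Let $\mathfrak m(T)$ be a vector of medians of the coordinates under $\mu_T$. Following \cite{BPR}, set
\[
\rho(r):=r^\al\mu_0(|v|>r).
\]

\begin{theorem}\label{thm2}
Let $\al>0$, and let $\mu_t$ be any solution such that $\mu_0$ is not a point mass. There is a positive function $L(T)=o(T^{1/a})$ with the following property. Let $\pi^T_t$ be the image of $\mu_{T+tL(T)^a}$ under $v\mapsto(v-\mathfrak m(T))/L(T)$. Every sequence of times $T\to+\infty$ has a subsequence along which $\pi_t^T$ converges weakly, for all $t\in\R$, to a solution $\pi_t$ of \eqref{eq}. Each $\pi_t$ is a p.m. without atoms, and
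\begin{equation}\label{tail}
\lim_{r\to+\infty}r^\al\,\pi_t(|v|>r)=1 .
\end{equation}
If $r\mapsto\mu_0(|v|>r)$ is regularly varying of index $-q$, with any $q>0$, then
\begin{equation}\label{rate}
L(T)\sim\left(\frac{q\,\E I^{(q-p)/a}}{\al\,\E I^{-1}}\;\rho(T^{1/a})\right)^{1/\al}\qquad(T\to+\infty).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
If $\al<0$, the only stationary p.m.'s are the point masses. If $\al>0$ there are others, and for each of them $r^\al\mu(|v|>r)$ has a finite positive limit as $r\to+\infty$.
\end{corollary}

Both theorems come from one argument. We fix $T$ and observe the solution, at times $t<T$, on the scale $(T-t)^{1/a}$ and around a moving centre. While it is close to a point mass on that scale, it obeys two differential inequalities. One says that the integral of $\Phi$ evolves at the exponential rate $\al$. The other says that this integral controls the distance to the point mass, up to a rapidly decaying term. Thus the point mass is stable in these variables when $\al<0$, and unstable when $\al>0$.

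\begin{remarks}
(a) When $\al<0$, no datum has a global solution in $L^1$, however smooth it is. When $\al\geq0$, initial atoms disappear at once.

(b) By convergence of types, \eqref{tail} determines $L$ up to asymptotic equivalence. For the same reason, and since $\al<2$, no recentring and rescaling of a solution with $\al>0$ has a nondegenerate limit of finite energy. For $\al<0$, Theorem \ref{thm1} shows that all such limits are point masses.

(c) Say that a solution explodes if $\sup_x\mu_T(|v-x|\leq r)\to0$ for every $r$. In the setting of Theorem \ref{thm2}, $\sup_x\mu_T(|v-x|\leq r_T)\to0$ if and only if $r_T=o(L(T))$. For regularly varying data, explosion therefore occurs if and only if $\rho(r)\to+\infty$, and \eqref{rate} is its exact rate. When $\al<0$ no solution explodes, however heavy its tail.

(d) We do not prove that the limit $\pi_t$ is unique or stationary. For $\al=0$ we do not determine the long-time behaviour.
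\end{remarks}

\begin{examples}
(1) For $d=3$ and constant $b$, the variable $X$ is uniform on $[0,1]$ and
\[
S(q)=\frac{2}{q+2}\Big[\beta^q+\frac{1-(1-\beta)^{q+2}}{\beta(2-\beta)}\Big]-1 .
\]
For $\beta=1/2$ this gives $3p=2+2^{2-p}$, so $p\approx1.234$, while $p\to2$ as $\beta\to1$. Hence, for $\gamma=-3/2$, strongly inelastic gases condense and weakly inelastic ones do not.

(2) Let $\al>0$ and $\mu_0(|v|>r)\sim r^{-q}$. Then $L(T)\sim C\,T^{(\al-q)/(a\al)}$. The gas explodes for $q<\al$ and cools for $q>\al$. The cooling exponent depends on $q$ even when the energy is finite.
\end{examples}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proof}
Step 1 sets up the differential inequalities. Steps 2 and 3 prove Theorem \ref{thm1}, and Steps 4--6 prove Theorem \ref{thm2}.

\medskip\noindent
\textbf{Step 1: }\textit{Shrinking frames.} In this step the solution may have any total mass $M\geq1$. For even $j\geq2$, fix a smooth radial function $\omega_j$, positive away from the origin, equal to $|v|^j$ for $|v|\leq1$ and to $|v|^{-D}$ for $|v|\geq2$.

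A \textit{frame} is given by a terminal time $T$, a starting time $t_0<T$ and a starting centre $x_0$. For $t_0\leq t<T$ put
\[
R:=(a(T-t))^{1/a},\qquad s:=-\log R\in[s_0,+\infty),
\]
so that $ds=R^{-a}dt$. Let $\nu_s$ be the image of $\mu_t$ under $v\mapsto(v-x(s))/R$. We write $\av\vphi:=\int\vphi\,d\nu_s$ and use a dot for $d/ds$. The centre is defined by
\[
\dot x=KRP,\qquad x(s_0)=x_0,\qquad P:=\av{\nabla\omega_2},\qquad K:=D+4 .
\]
The right-hand side is Lipschitz in $x$ and bounded by $Ce^{-s}$. So $x(s)$ exists for all $s\geq s_0$ and has a limit as $s\to+\infty$. For $\vphi\in C_b^2$ with $v\cdot\nabla\vphi$ bounded, \eqref{eq} becomes
\begin{equation}\label{frame}
\frac{d}{ds}\av\vphi=\av{v\cdot\nabla\vphi}-KP\cdot\av{\nabla\vphi}+\frac12\iint\CT\vphi\,d\nu_s\,d\nu_s .
\end{equation}
With $\psi(r):=\exp(-r^{-a}/a)$, we follow the quantities
\[
y:=\av\Phi,\qquad z:=\av{\omega_2},\qquad n:=\av\psi,\qquad m:=\nu_s(|v|\leq1).
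\]
Note that $0\leq M-m\leq Cn$.

\begin{lemma}\label{key}
Let $N\geq4$ be even. There are $\delta_0,\kappa\in(0,1)$ and $C_*,C_0\geq1$, depending only on $d,a,\beta,b,M,N$, with the following property. Put
\[
Z:=\av{\omega_N}+C_*z^{N/2-1},\qquad\eta:=|m-1|+Z^\kappa .
\]
Then $y\leq C_0Z$. Whenever $\eta\leq\delta_0$, one also has $z^{1/2}\leq Z^\kappa$ and
\begin{gather}
\dot Z\leq-(D+1)Z+C_0y,\label{Z}\\
-C_0\eta Z\leq\dot y-\al y\leq C_0(\eta+n)Z,\label{y}\\
|\dot n|\leq C_0Z^\kappa.\label{n}
\end{gather}
\end{lemma}

The proof is in Appendix D. We take $N=4$, in which case $Z\asymp z$, unless another value is mentioned. Put $\vth_0:=1/(2C_0)$. We shall use three consequences.

\begin{itemize}
\item[(P1)] If $m\geq m_*>0$ for all large $s$, then $\mu_T$ has an atom of mass at least $m_*$ at $\lim x(s)$. This follows from weak continuity.
\item[(P2)] If $\eta\leq\delta_0$ and $y\leq\vth_0Z$, then $\dot Z\leq-(D+\frac12)Z$.
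\item[(P3)] Let $\al\geq0$ and $0<\vth\leq\vth_0$. On an interval where $Z>0$ and $\eta\leq\min(\delta_0,\vth/C_0)$, the inequality $y\geq\vth Z$ persists once it holds. Indeed, where $y=\vth Z$ we have $\dot y-\vth\dot Z\geq\vth(D-\frac12)Z>0$.
\end{itemize}
If $M=1$, then $\eta\leq Cn+Z^\kappa$. So $\eta$ is small as long as the continuous functions $n$ and $Z$ are small.

\medskip\noindent
\textbf{Step 2: }\textit{Condensation for $\al<0$.} Take $t_0=0$ and $x_0=0$. Initially $Z+n\leq C\veps_T$, and we may assume that $\veps_T$ is small. Let $\lambda:=|\al|/(2C_0)$ and $W:=y+\lambda Z$. As long as $\eta\leq\delta_0$ and $C_0(\eta+n)\leq\lambda$, \eqref{Z} and \eqref{y} give
\[
\dot W\leq\tfrac\al2\,y-\lambda DZ\leq\tfrac\al2\,W .
\]
Hence $Z\leq C\veps_Te^{\al(s-s_0)/2}$, and then $n\leq C\veps_T^\kappa$ by \eqref{n}. These bounds keep $n$ and $Z$ small, so by continuity they hold for all $s$. Thus $m\geq1-C\veps_T^\kappa$, and (P1) gives Theorem \ref{thm1}(i).

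\medskip\noindent
\textbf{Step 3: }\textit{Absence of atoms for $\al\geq0$.} By Proposition \ref{support}, it suffices to show that $\mu_T$ is a point mass whenever it has an atom. Suppose instead that $\mu_T(\{0\})=1/M$ with $M>1$. Replace $\mu_t$ by $M\mu_{Mt}$ and $T$ by $T/M$, so that the atom has mass $1$.

The images of $\mu_{T+R^at}$, $t\leq0$, under $v\mapsto v/R$ are solutions. At $t=0$ they converge vaguely, as $R\to0$, to the unit mass at the origin. By Propositions \ref{compact} and \ref{support}, the same is true at $t=-1/a$. Consequently, in a frame with terminal time $T$, the vector $\zeta:=x/R$ satisfies
\[
\dot\zeta=\zeta+KP=-(2K-1)\zeta+o(1)\qquad(s\to+\infty),
\]
uniformly for $|\zeta|\leq1$. Starting with $x_0=0$ and $t_0$ close to $T$, we get $\zeta\to0$. So $\nu_s$ also converges vaguely to the unit mass at the origin, and $y,Z,\eta\to0$.

The measure $\mu_T$ charges an open annulus with positive inner radius. The masses that $\mu_t$ gives to it are bounded below for $t$ near $T$, whence $Z\geq ce^{-Ds}$. By (P2), the inequality $y\leq\vth_0Z$ cannot hold for all large $s$. By (P3), therefore,
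\begin{equation}\label{cone}
y\geq\vth_0Z>0\quad\text{for all large }s .
\end{equation}
Now \eqref{y} gives $\dot y\geq(\al-o(1))y$. For $\al>0$ this contradicts $y\to0$. For $\al=0$ one must show that the error is integrable, and this is done in Appendix E.

\medskip\noindent
\textbf{Step 4: }\textit{Growth in the unstable direction.} From now on $\al>0$, $M=1$, and $\mu_0$ is not a point mass, so that $y,Z>0$ in every frame. The subscript $0$ on $y,z,Z,n,R$ denotes the value at $s_0$. The next argument is a bootstrap of the kind used in \cite{GS}.

Fix $N$ and $\vth\in(0,\vth_0]$, suppose $y_0\geq\vth Z_0$, and put $Y(s):=y_0e^{\al(s-s_0)}$. We claim that there are $\delta,C>0$, independent of the frame, such that
\begin{equation}\label{growth}
Z\leq CY,\qquad n\leq n_0+CY^\kappa,\qquad|\log(y/Y)|\leq C\big(Y^\kappa+n_0(s-s_0)\big)
\end{equation}
at every $s\geq s_0$ for which $Y(s)\leq\delta$ and $n_0(1+s-s_0)\leq\delta$.

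Choose $\delta'$ so that $n,Z\leq\delta'$ implies the smallness condition in (P3). As long as $n,Z\leq\delta'$ and $y\leq2Y$, we have $Z\leq y/\vth\leq2Y/\vth$. Then \eqref{n} gives the second bound in \eqref{growth}, and \eqref{y} gives
\[
\Big|\frac d{ds}\log(y/Y)\Big|\leq C(n_0+Y^\kappa).
\]
Integration gives the third bound. If $\delta$ is small, these bounds imply $n,Z<\delta'$ and $y<2Y$ in the stated range of $s$. The claim follows by continuity.

\medskip\noindent
\textbf{Step 5: }\textit{Identification of the tail.} A \textit{seed} is a choice, for every large $T$, of a frame with terminal time $T$ such that, for some fixed $N$ and $\vth\in(0,\vth_0]$,
\begin{equation}\label{seed}
y_0\geq\vth Z_0,\qquad y_0\to0,\qquad n_0\log(1/y_0)\to0\qquad(T\to+\infty).
\end{equation}
Seeds are constructed in Step 6. Given one, define $L=L(T)$ by
\begin{equation}\label{defL}
JL^\al=R_0^\al\,y_0,\qquad J:=\frac\al a\,\E I^{-1}.
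\end{equation}
Then $L/R_0\to0$, and in particular $L=o(T^{1/a})$.

Fix $t\in\R$ and a large $\lambda$. Consider the frame with the same starting time and centre, but with terminal time $T+(t+\lambda^a/a)L^a$. Its initial radius is $R_0(1+o(1))$. Since $|v\cdot\nabla\Phi|\leq C\omega_N$ and $|v\cdot\nabla\omega_j|\leq C\omega_j$, its initial values of $y$ and $Z$ are $y_0(1+o(1))$ and $Z_0(1+o(1))$. Its initial value of $n$ is at most $C(n_0+Z_0)$. So it satisfies \eqref{seed} with $\vth/2$.

At time $T+tL^a$ this frame has radius $\lambda L$. There $Y=(J+o(1))\lambda^{-\al}$ and $s-s_0=O(\log(1/y_0))$. By \eqref{growth}, with constants independent of $\lambda$,
\begin{equation}\label{attime}
Z\leq C\lambda^{-\al},\qquad n+|\lambda^\al y-J|\leq C\lambda^{-\kappa\al}+o(1).
\end{equation}

We now move the centre to the median. Chebyshev's inequality gives $\nu_s(|v|\leq2\sqrt z)\geq m-\frac14>\frac12$. Hence any vector $\zeta$ of medians of $\nu_s$ satisfies $|\zeta|\leq2\sqrt{dz}\leq1$. Since
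\[
|\Phi(v-\zeta)-\Phi(v)|\leq C|\zeta|\big(\omega_N(v)+|\zeta|^N\big),
\]
the translation changes $y$ by at most $CZ^{1+\kappa}$. Let $\tilde\pi^T$ be $\pi^T_t$ centred at its medians. From \eqref{attime},
\begin{equation}\label{limsup}
\limsup_{T\to+\infty}\left\{\tilde\pi^T(|v|>2\lambda)+\Big|\lambda^\al\!\int\Phi(v/\lambda)\,\tilde\pi^T(dv)-J\Big|\right\}\leq C\lambda^{-\kappa\al}.
\end{equation}

For $t=0$ this shows that $\pi_0^T$ is tight along any sequence $T\to+\infty$. Since $T/L^a\to+\infty$, Proposition \ref{compact} yields a subsequence and a limit solution $\pi_t$, $t\in\R$. For fixed $t$ the medians of $\pi_t^T$ are then bounded. Passing to the limit in \eqref{limsup}, we find a translate $\tilde\pi$ of $\pi_t$ such that
\begin{equation}\label{abel}
\lim_{\tau\to+\infty}\int|v|^\al k(\tau|v|^{-a})\,\tilde\pi(dv)=J .
\end{equation}

We use Wiener's second Tauberian theorem \cite{Wie}, in the following form. Let $\mathcal W$ be the class of continuous $H$ on $\R$ with $\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|H|<+\infty$, and let $U$ be a measure with $\sup_xU([x,x+1])<+\infty$. If $H*U(x)\to c\int H$ as $x\to+\infty$ for one $H\in\mathcal W$ whose Fourier transform has no real zeros, then the same holds for every $H\in\mathcal W$.

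Take $H(x)=k(e^x)$, and let $U$ be the image of $|v|^\al\tilde\pi(dv)$ under $v\mapsto a\log|v|$. By Proposition \ref{flux}, $H\in\mathcal W$ and its Fourier transform $\E I^{-1+i\lambda}$ has no zeros. Relation \eqref{abel} is the hypothesis, with $c=\al/a$. It also gives the bound on $U$, because $H>0$ and $U$ is finite on left half-lines. Now approximate $H_1(x):=e^{\al x/a}\I_{\{x<0\}}$ from above and below by elements of $\mathcal W$. We obtain
\[
r^\al\tilde\pi(|v|>r)=H_1*U(a\log r)\longrightarrow1 .
\]
This limit is unaffected by translations, so \eqref{tail} holds. In particular $\pi_t$ is not a point mass, and by Step 3 it has no atoms.

\medskip\noindent
\textbf{Step 6: }\textit{Construction of seeds.} For a general datum, start a frame at $t_0=0$, $x_0=0$, so that $Z+n\leq C\veps_T$ initially. As long as $y<\vth_0Z$, (P2) and \eqref{n} show that $Z$ decays exponentially and that $n\leq C\veps_T^\kappa$. By (P1) and Step 3 this cannot last forever. So there is a first $s_*$ at which $y\geq\vth_0Z$.

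If $y(s_*)\geq\veps_T$, stop at $s_*$. Otherwise continue until $y=\veps_T$. During this second stage, as long as $n$ is small, (P3) gives $Z\leq y/\vth_0$ and \eqref{y} gives $\dot y\geq\al y/2$. Hence the stage is finite, and by \eqref{n} it increases $n$ by at most $C\veps_T^\kappa$. In both cases, at the stopping time,
\[
y\geq\vth_0Z,\qquad\veps_T\leq y\leq C\veps_T,\qquad n\leq C\veps_T^\kappa .
\]
The frame restarted from that time and centre is a seed.

Now let $\bar F(r):=\mu_0(|v|>r)$ be regularly varying of index $-q<0$. Let $\phi\geq0$ be a nonzero $C^1$ function with $\phi(0)=0$ and $|r\phi'|\leq C\min(r^N,1)$, where $N>q$. Potter's bounds \cite[Theorem 1.5.6]{BGT} and dominated convergence give
\begin{equation}\label{karamata}
\int\phi(|v|/R)\,\mu_0(dv)=\int_0^\infty\phi'(r)\bar F(Rr)\,dr\sim q\,\bar F(R)\int_0^\infty\phi(r)r^{-q-1}dr\qquad(R\to+\infty).
\end{equation}
Take $t_0=0$ and $x_0=0$. By \eqref{karamata}, the initial values of $y$, $n$ and $\av{\omega_N}$ are all of exact order $\bar F(R_0)$. Also $z_0=O(R_0^{-q'})$ for $0<q'<\min(q,2)$. If $N$ is so large that $(N/2-1)q'>q$, then $Z_0\asymp y_0$ and \eqref{seed} holds. For this seed, \eqref{defL} and \eqref{karamata} give
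\[
JL^\al=\int|v|^\al k(T|v|^{-a})\,\mu_0(dv)\sim q\,\rho(T^{1/a})\int_0^\infty r^{\al-q-1}k(r^{-a})\,dr=\frac qa\,\E I^{(q-p)/a}\,\rho(T^{1/a}).
\]
This is \eqref{rate}.\qed

\appendix
\section{Proof of Proposition \ref{compact}}
For $\vphi\in C_b^2$ the function $\CT\vphi$ is continuous off the diagonal, since $\sigma$ can be realized locally as a continuously varying rotation of a fixed random vector. By \eqref{basic} it is bounded and continuous everywhere, and it vanishes at infinity if $\vphi$ has compact support. The Arzel\`a--Ascoli theorem therefore gives a vague limit that satisfies the integrated form of \eqref{eq} for compactly supported $\vphi$.

Let $\chi$ be a smooth cutoff equal to $1$ near the origin, and $\chi_R:=\chi(\cdot/R)$. By \eqref{basic}, $|\CT\chi_R|\leq CR^{-a}$. So the limit has constant mass. This gives its weak continuity and the last assertion of the proposition. Equation \eqref{eq} extends to $\vphi\in C_b^2$ by dominated convergence applied to $\vphi\chi_R$.

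For existence, replace $|u|^{-a}$ by $\min(|u|^{-a},j)$ and call the resulting operator $\CT_j$. The truncated equation has a bounded rate, and Picard iteration in total variation solves it. Since $\CT_j\vphi\to\CT\vphi$ uniformly, the preceding argument gives a solution as $j\to\infty$.

\section{Proof of Proposition \ref{flux}}
The $L^j$ norm of $\xi^a$ is less than $1$ for every $j$, so $I$ has all positive moments. Since $I$ has the law of $E_0+\xi^aI$, with independent variables on the right,
\[
k(s)=\E\big[e^{-(s-\xi^aI)}\,\I_{\{\xi^aI<s\}}\big].
\]
Thus $k$ is continuous, positive, at most $1$, and at most $e^{-s/2}+\PP(I>s/2)$. Differentiating,
\begin{equation}\label{kode}
k'(s)+k(s)=\E\big[\xi^{-a}k(s\xi^{-a})\big].
\end{equation}

The bounds on $b$ give $\PP(\xi^a\leq x)\asymp x^h$ for $x\leq1$, where $h:=(p+d-1)/a$. Hence $k(s)\asymp\E\min(1,(s/I)^h)$ for $s\leq1$, and so $k(s)\geq cs^h$. Suppose $k(s)\leq Cs^{h'}$, and let $h'':=\min(h'+\frac12,h)$. Then $\E I^{-h''}<+\infty$, so $k(s)\leq Cs^{h''}$. Starting from $h'=0$, finitely many repetitions prove (i).

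By \eqref{kode} and the definition of $\xi$, we have $\CL\Phi(r)=r^{\al-a}k'(r^{-a}/a)$, which is \eqref{eigen}. Consider the class of continuous functions that are $O(\min(r^N,r^{-D}))$ for every $N$. It contains $\Phi$. It is stable under $\CL$, because $A\geq1-\beta$ and $\E(1+Br)^{-D}\leq Cr^{1-d}$. Since $r\partial_r\CL=\CL(r\partial_r-a)$, (ii) follows from \eqref{eigen} by induction.

Integrating \eqref{kode} against $s^{i\lambda}$ gives
\[
i\lambda\,\E I^{-1+i\lambda}=(1-\E\xi^{ia\lambda})\,\E I^{i\lambda}.
\]
Letting $\lambda\to0$ yields $\E I^{-1}=-a\,\E\log\xi=a|S'(p)|$. For $\lambda\neq0$ the first factor on the right is not zero, because $\xi$ has a density. As for the second, $I=\int_0^\infty e^{-\Xi_t}dt$ for a compound Poisson subordinator $\Xi$. Bertoin and Yor \cite{BY} proved that, for any such functional, there is an independent positive variable $I^*$ such that $II^*$ is standard exponential. Hence $\E I^{i\lambda}\,\E(I^*)^{i\lambda}=\Gamma(1+i\lambda)\neq0$, and (iii) follows.

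\section{Proof of Proposition \ref{support}}
Let $F$ be the support of $\mu_T$ and fix $\delta>0$. We first show, by an iteration of De Giorgi type, that $\mu_t$ is carried by the $2\delta$-neighbourhood of $F$ for $t\leq T$ close to $T$. For $j\geq1$ and $\tau\leq\min(1,T)$ put
\[
r_j:=2\delta-\frac\delta j,\qquad h_j:=r_{j+1}-r_j,\qquad Y_j:=\sup_{T-\tau\leq t\leq T}\mu_t\big(\mathrm{dist}(\cdot,F)\geq r_j\big).
\]
Choose a smooth $\chi$ with values in $[0,1]$ and $|\nabla^2\chi|\leq Ch_j^{-2}$, equal to $0$ within distance $r_j+2h_j/3$ of $F$ and to $1$ at distance $r_{j+1}$ or more.

If $|u|\geq h_j/3$, then $\CT\chi\geq-Ch_j^{-a}(\chi(v)+\chi(w))$. If $|u|<h_j/3$, then $|\CT\chi|\leq Ch_j^{-a}$, and $\CT\chi=0$ unless both $v$ and $w$ are at distance at least $r_j$ from $F$. Thus
\[
-\frac d{dt}\int\chi\,d\mu_t\leq Ch_j^{-a}\Big(\int\chi\,d\mu_t+Y_j^2\Big),\qquad\int\chi\,d\mu_T=0 .
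\]
Gronwall's lemma gives $Y_{j+1}\leq\exp(Ch_j^{-a})Y_j^2$, and so
\[
2^{-j}\log Y_j\leq\tfrac12\log Y_1+C\sum_{i\geq1}2^{-i}h_i^{-a}.
\]
The series converges, and $Y_1\to0$ as $\tau\to0$ by weak continuity. For small $\tau$ we get $Y_j\to0$, which is the assertion.

Now take $\vphi\geq0$ in $C^2$ with compact support disjoint from $F$. Then $\int\vphi\,d\mu_t$ vanishes in a left neighbourhood of $T$, so $\iint\CT\vphi\,d\mu_Td\mu_T=0$. On $F\times F$ the function $\CT\vphi$ is continuous and nonnegative, hence zero. Therefore $F$ contains every possible outcome of a collision between two of its points.

If $F$ has two distinct points, it thus contains a sphere, which we may centre at the origin. For orthogonal $v,w$ on this sphere, the choice $\sigma=(v+w)/|u|$ gives $v'=v+\beta w$. So $F$ contains the concentric sphere enlarged by the factor $\sqrt{1+\beta^2}$, and by repetition $F$ is unbounded.

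Hence a bounded $F$ is a single point. By the first part, $\mu_t$ then has bounded support, and so is a point mass, in a left neighbourhood of $T$. The set of times at which $\mu_t$ is a point mass is also closed, so it contains $[0,T]$. On this interval the right-hand side of \eqref{eq} vanishes.

\section{Proof of Lemma \ref{key}}
Put $z_N:=\av{\omega_N}$, $\ell:=\av{|v|\I_{\{|v|\leq1\}}}$, $g:=\av{|v|^{-a}\I_{\{|v|>1\}}}$ and $\kappa:=a/(D(N-2))$. The bound $y\leq CZ$ follows from Proposition \ref{flux}. We may assume $Z\leq1$, so that $z\leq Z^{2/(N-2)}\leq1$. By H\"older's inequality,
\begin{equation}\label{holder}
\ell+|P|\leq Cz^{1/2},\qquad g\leq\av{|v|^{-a/2}\I_{\{|v|>1\}}}\leq Cz^{a/(2D)},\qquad z^{1/2}\leq z^{a/(2D)}\leq Z^\kappa .
\end{equation}

Since $\CT\vphi$ is symmetric, in pointwise bounds we assume $|w|\leq r:=|v|$. Each of $v',w'$ has a bounded density on a sphere of radius $\beta|u|/2$, so $\PP(|v'|\leq x)\leq C(x/|u|)^{d-1}$. As $a/2<d-1<D$,
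\begin{equation}\label{sphere}
\E(1+|v'|)^{-D}\leq C|u|^{1-d},\qquad\E(1+|v'|)^{-a/2}\leq C|u|^{-a/2},
\end{equation}
and likewise for $w'$. It follows that
\begin{equation}\label{upper}
\CT\vphi\leq C(1+r)^{-D}\qquad\text{for }\vphi=\omega_2,\ \omega_N,\ \Phi .
\end{equation}
Indeed, use \eqref{basic} if $r\leq1$ or $|u|\leq r/2$. Otherwise drop the negative terms and use \eqref{sphere}.

Let $\CB$ be the closed ball of radius $r_0\leq1/3$ about the origin, with $r_0$ to be fixed below. Collisions between points of $\CB$ stay in the unit ball. Outside $\CB$ we have $(1+r)^{-D}\leq C\Phi$, with $C$ depending on $r_0$. So, by \eqref{upper}, pairs outside $\CB\times\CB$ contribute at most $Cy$ to $\dot z$ and to $\dot z_N$. Once $r_0$ is fixed, we take $\delta_0$ so small that $m\geq3/4$ and $\nu_s(\CB)\geq m-z/r_0^2\geq1/2$.

\medskip\noindent
\textit{Bound for $\dot z$.} Put $z_\CB:=\av{|v|^2\I_\CB}$, $\bar v:=\av{v\I_\CB}$ and $G:=\iint_{\CB\times\CB}|u|^{2-a}d\nu_sd\nu_s$. On $\CB\times\CB$ one has $\CT\omega_2=S(2)|u|^{2-a}$. Since $K=D+4$, \eqref{frame} gives
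\[
\dot z+(D+2)z\leq Kz_\CB-K|P|^2-\tfrac12|S(2)|G+Cy .
\]
Now $\iint_{\CB\times\CB}|u|^2d\nu_sd\nu_s=2\nu_s(\CB)z_\CB-2|\bar v|^2$ and $|P-2\bar v|\leq Cy$. Hence
\[
z_\CB\leq(2r_0)^aG+|P|^2+Cy .
\]
If $K(2r_0)^a\leq|S(2)|/4$, we obtain
\begin{equation}\label{zdot}
\dot z\leq-(D+2)z-\tfrac14|S(2)|G+Cy .
\end{equation}

\medskip\noindent
\textit{Bound for $\dot z_N$.} This is an estimate of Povzner type. On $\CB\times\CB$ the function $\CT\omega_N$ is continuous and homogeneous of degree $N-a$, and it equals $S(N)r^{N-a}$ when $w=0$. As $S(N)<0$, there are $c_1,C_1>0$ and $\lambda\in(0,1)$, independent of $r_0$, such that $\CT\omega_N\leq C_1r^{N-a}$ always and $\CT\omega_N\leq-c_1r^{N-a}$ for $|w|\leq\lambda r$. So these pairs contribute at most
\[
\int_\CB|v|^{N-a}\Big[-c_1\nu_s\big(|w|\leq\lambda|v|\big)+C_1\nu_s\big(\lambda|v|<|w|\leq1\big)\Big]\nu_s(dv).
\]
By Chebyshev's inequality, the bracket is at most $-c_1/2$ when $|v|\geq C\sqrt z$. The contribution is therefore at most
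\[
-\tfrac12c_1r_0^{-a}\av{|v|^N\I_\CB}+Cz^{N/2-1}.
\]
By Young's inequality, the first two terms of \eqref{frame} add at most $(N+1)\av{|v|^N\I_\CB}+C|P|^N+Cy$. Fix $r_0$ so that also $c_1r_0^{-a}/2\geq N+D+3$. Then, for some $C_*\geq1$,
\[
\dot z_N\leq-(D+2)z_N+Cy+C_*z^{N/2-1}.
\]
By \eqref{zdot}, the derivative of $z^{N/2-1}$ is at most $-(D+2)z^{N/2-1}+Cy$. This proves \eqref{Z}.

\medskip\noindent
\textit{Bounds for $\dot y$.} For $\vphi=\Phi$ or $\psi$, define
\[
\CE\vphi(v,w):=\CT\vphi(v,w)-\CL\vphi(|v|)\I_{\{|w|\leq1\}}-\CL\vphi(|w|)\I_{\{|v|\leq1\}}.
\]
The last term of \eqref{frame} equals $m\av{\CL\vphi}+\frac12\iint\CE\vphi\,d\nu_sd\nu_s$. We claim that
\begin{align}
|\CE\Phi|&\leq C|w|\,\omega_N(v)+Cr^{-a}\I_{\{r>1\}}\,\omega_N(w)&&(|w|\leq1),\label{e1}\\
-Cr^{-a}\omega_N(w)\leq\CE\Phi&\leq C\omega_N(v)&&(|w|>1).\label{e2}
\end{align}

Let $|w|\leq1$. If $|w|\geq r/2$, every term of $\CE\Phi$ is $O(r^{N+1})$, because $\Phi$ vanishes to infinite order at $0$. If $|w|<r/2$, write
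\begin{multline*}
\CT\Phi-\CL\Phi(r)=|u|^{-a}\,\E\big[\Phi(|v'|)-\Phi(Ar)+\Phi(|w'|)-\Phi(Br)\big]\\
-|u|^{-a}\Phi(|w|)+\big(r^a|u|^{-a}-1\big)\CL\Phi(r).
\end{multline*}
Here $\big||v'|-Ar\big|\leq2|w|$, $\big||w'|-Br\big|\leq2|w|$ and $\big|r^a|u|^{-a}-1\big|\leq C|w|/r$. For $r\leq1$ all three terms, and $\CL\Phi(|w|)$ as well, are $O(|w|r^N)$. For $r>1$ the expectation is bounded in modulus by
\[
C|w|\,\E\big[(1+Ar)^{-D}+(1+Br)^{-D}\big]\leq C|w|r^{1-d}.
\]
This gives \eqref{e1}.

For $|w|>1$ we have $\CE\Phi=\CT\Phi$, and the upper bound in \eqref{e2} is \eqref{upper}. For the lower bound, \eqref{basic} gives $|\CT\Phi|\leq Cr^{-a-D}$ if $|u|\leq r/2$. If $|u|>r/2$, drop the positive terms.

Integrating \eqref{e1} and \eqref{e2}, and using $|\nabla\Phi|\leq C\omega_N$, we find
\begin{equation}\label{yfine}
-C(\ell+g+|P|)z_N\leq\dot y-\av{r\Phi'+m\CL\Phi}\leq C(\ell+g+|P|+n)z_N .
\end{equation}
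Now \eqref{y} follows from \eqref{eigen}, \eqref{holder} and $|\CL\Phi|\leq C\omega_N$.

\medskip\noindent
\textit{Bound for $\dot n$.} The function $\psi$ is bounded and Lipschitz, and it vanishes to infinite order at $0$. The same computation gives $|\CE\psi|\leq C|w|\min(r^2,r^{-a})$ for $|w|\leq1$. For $|w|>1$, apply \eqref{basic} to $1-\psi$ when $|u|\leq r/2$, and the second part of \eqref{sphere} otherwise. This gives $|\CE\psi|\leq Cr^{-a}|w|^{-a/2}$. Since $r\psi'=r^{-a}\psi$, we obtain
\begin{equation}\label{nfine}
|\dot n-\av\Psi|\leq C\eta(z+g),\qquad\Psi:=r\psi'+\CL\psi=r^{-a}\,\E[\psi(Ar)+\psi(Br)].
\end{equation}
As $\Psi\leq C\min(r^2,r^{-a})$, \eqref{n} follows from \eqref{holder}.

\section{The case $\al=0$ of Theorem \ref{thm1}}
We resume Step 3. There $N=4$, $\eta\to0$, $y\to0$, and $0<z\leq Cy$ for large $s$ by \eqref{cone}. We first show that $\ell+g+|P|$ is integrable near $s=+\infty$.

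We have $\Psi(r)\geq r^{-a}\psi((1-\beta)r)$, so $g\leq C\av\Psi$. Also, for every $\veps>0$ there is $C_\veps$ with $\Phi\leq\veps\omega_2+C_\veps\Psi$. Together with $z\leq Cy$, this gives $z\leq C\av\Psi$. By \eqref{nfine}, $\dot n\geq c(z+g)$ for large $s$. Since $n\leq M$, the functions $z$ and $g$ are integrable. Then $G$ is integrable by \eqref{zdot}.

Apply \eqref{frame} to the components of $\nabla\omega_2$, which equals $2v$ in the unit ball. By conservation of momentum $\CT\nabla\omega_2$ vanishes on $\CB\times\CB$, and by \eqref{basic} it is $O((1+r)^{-a})$ elsewhere. Thus
\[
\dot P=(1-2Km)P+O(z+g),
\]
and $|P|$ is integrable because $m\to1$. Next, $\nu_s(\CB)|v|\leq|\bar v|+\int_\CB|v-w|\,\nu_s(dw)$. On $\CB\times\CB$ we have $|u|\leq|u|^{2-a}$, since $a=p>1$. Hence $\ell\leq C(G+|P|+z)$, and $\ell$ is integrable.

It remains to remove the error caused by $m\neq1$. Put
\[
\bar m(s):=a\int_s^\infty e^{a(s-s')}m(s')\,ds',\qquad\tilde\Phi(s,r):=k\big(\bar m(s)r^{-a}/a\big),\qquad\tilde y:=\av{\tilde\Phi}.
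\]
Then $\bar m\to1$ and $d\bar m/ds=a(\bar m-m)$ almost everywhere. By \eqref{kode},
\[
\partial_s\tilde\Phi+r\partial_r\tilde\Phi+m\CL\tilde\Phi=r^{-a}k'(\bar mr^{-a}/a)\,\big[(\bar m-m)-\bar m+m\big]=0 .
\]
The function $\tilde\Phi$ is a dilate of $\Phi$ by a factor tending to $1$. So the proof of \eqref{yfine} applies to it with uniform constants, and $\tilde y=y+o(z)\sim y$. We get
\[
\frac d{ds}\log\tilde y\geq-C(\ell+g+|P|).
\]
Therefore $\tilde y$ stays away from $0$, which contradicts $y\to0$.

\section{Proof of Corollary \ref{cor}}
The case $\al<0$ follows from Theorem \ref{thm1}(i). Let $\al>0$. If $\mu$ is stationary and not a point mass, the limit $\pi_0$ in Theorem \ref{thm2} is, by convergence of types, a translate of a dilate of $\mu$. This gives the statement on the tail.

For existence, let $\veps\in(0,1)$ and let $\varsigma$ be the uniform p.m. on the unit sphere. With $\CT_j$ as in Appendix A, define $\mu\mapsto\mu'$ by
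\[
(j+\veps)\int\vphi\,d\mu'=j\int\vphi\,d\mu+\frac12\iint\CT_j\vphi\,d\mu\,d\mu+\veps\int\vphi\,d\varsigma .
\]
This is a continuous map of the compact convex set of isotropic p.m.'s with $\int|v|^2d\mu\leq1$ into itself. It has a fixed point by the Schauder--Tychonoff theorem. Letting $j\to\infty$, we find $\mu^\veps$ in the same set such that
\begin{equation}\label{source}
\frac12\iint\CT\vphi\,d\mu^\veps d\mu^\veps=\veps\int\vphi\,d(\mu^\veps-\varsigma)
\end{equation}
for $\vphi\in C_b^2$. In particular $\mu^\veps$ is not a point mass.

Fix $q\in(a,p)$. By uniform integrability, \eqref{source} also holds for $\vphi=(L^2+|v|^2)^{q/2}$, $L>0$. For this $\vphi$ its right-hand side is nonpositive, by Jensen's inequality. Suppose $\mu^\veps(|v|>L)\leq\delta$, and take $L$ as the unit of velocity. For $|w|\leq r=|v|$ one has $|\CT\vphi|\leq C(1+r)^{q-a}$. If moreover $|w|\leq1$ and $r\geq r_1$, with $r_1$ large, then $\CT\vphi\geq\frac12S(q)r^{q-a}$. Hence
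\[
0\geq\big(\tfrac12S(q)(1-\delta)-C\delta\big)\int_{|v|\geq r_1}|v|^{q-a}d\mu^\veps-C .
\]
Since $S(q)>0$, a small fixed $\delta$ gives $\int|v/L|^{q-a}d\mu^\veps\leq C$ in the original units.

Let $L_\veps$ be the infimum of all $L>0$ with $\mu^\veps(|v|>L)\leq\delta$. It is positive by the last bound, and at most $\delta^{-1/2}$. The images of $\mu^\veps$ under $v\mapsto v/L_\veps$ are tight and isotropic, and they give mass at least $\delta$ to $\{|v|\geq1\}$. For them, the left-hand side of \eqref{source} is $O(\veps L_\veps^a)$ when $\vphi\in C_b^2$. Any limit point as $\veps\to0$ is stationary and is not a point mass.

\end{document}
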